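\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\HH}{\mathbb H}
\newcommand{\CH}{\mathcal H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CN}{\mathcal N}
\newcommand{\CV}{\mathcal V}
\newcommand{\al}{\mathsf A}
\newcommand{\tW}{\widetilde W}
\newcommand{\tI}{\widetilde I}
\newcommand{\wc}{\operatorname{wc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\sp}{\operatorname{sp}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{quest}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\title{Affine cells and monodromy of quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

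\begin{document}

\begin{abstract}
Let $e$ be a nilpotent element of a simple Lie algebra. The trigonometric Gaudin Hamiltonians are commuting operators on the cohomology of the Springer fibre of $e$. They describe quantum multiplication by divisors on the Slodowy variety. For real parameters they are diagonalizable, and moving the parameter permutes their joint eigenspaces.

We prove that these eigenspaces are labelled by the orbits of the component group on Lusztig's canonical basis, and that their monodromy is the wall-crossing action of the affine cactus group. This establishes, for all Slodowy varieties, the affine form of a conjecture of Halacheva, Kamnitzer, Rybnikov and Weekes. It also identifies the one-sided Kazhdan-Lusztig cells of every affine Weyl group with eigenspaces of Gaudin Hamiltonians.

The main tool is a comparison between harmonic maps to Bruhat-Tits buildings over $\Q((v))$ and over $\Q_p$. We show that the spectral covers of the $p$-adic maps lie in level sets of the Calogero-Moser system, and that this forces the limits of the eigenprojections to be integral.
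\end{abstract}

\maketitle

\section{Introduction}

\subsection{Springer fibres and their canonical bases}
Let $G$ be a complex simple group of adjoint type, with Lie algebra $\fg$, Cartan subalgebra $\fh$ and root lattice $Q$. Let $\tW=W\ltimes Q$ be the affine Weyl group, with simple reflections $s_i$, $i\in\tI$, and let $\CH$ be its Hecke algebra over $\Z[v^{\pm1}]$. A nilpotent element $e\in\fg$ has a Springer fibre $\CB_e$, and its centralizer has a finite group of components $A(e)$.

The algebra $\CH$ acts on $K^{\C^\times}(\CB_e)$. Lusztig \cite{L3} conjectured, and Bezrukavnikov-Mirkovi\'c \cite{BM} proved, that this module has a canonical basis $Y_e$. The set $Y_e$ labels the simple modules over the Lie algebra in large characteristic which have $p$-character $e$ and a fixed regular integral central character.

Each non-empty $J\subsetneq\tI$ determines a face of the fundamental alcove $\al$, and a finite parabolic subgroup with longest element $w_J$. The wall-crossing functor through this face acts on $K$-theory by $T_{w_J}$. It gives an involution $\wc_J$ of $Y_e$ (see Section~\ref{se:wc}). These involutions satisfy the relations of the cactus group of $\tW$, which Davis-Januszkiewicz-Scott \cite{DJS} obtained as the equivariant fundamental group of a real blow-up of the reflection arrangement.

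Halacheva-Kamnitzer-Rybnikov-Weekes \cite{HKRW} realized the cactus group actions on crystals as the monodromy of Bethe vectors. At the end of their introduction, they proposed that this is one case of a principle valid for conical symplectic resolutions. Eigenlines of equivariant quantum cohomology should correspond to simple modules over a quantization, and their monodromy should be given by wall-crossing, possibly for an affine version of the cactus group. For the Slodowy variety of $e$, which retracts onto $\CB_e$, this is the following problem.

\begin{quest}
Can the set $Y_e$, with its wall-crossing involutions, be read off from the spectrum of quantum multiplication?
\end{quest}

\subsection{Gaudin Hamiltonians and their eigenspaces}
Let $M_e$ be the $\C^\times$-equivariant cohomology of $\CB_e$, specialized at a non-zero value of the equivariant parameter. It is a module over the graded affine Hecke algebra. This algebra contains commuting elements $H_\xi(x)$, $\xi\in\fh^*$, which depend on a point $x\in\al$ (see \eqref{eq:H}). Up to normalization, they are the operators of quantum multiplication by divisors at the unitary K\"ahler parameter $e^{2\pi ix}$. This was shown by Braverman-Maulik-Okounkov \cite{BMO} for the Springer resolution, and for Slodowy varieties at least in simply-laced type. We work with the operators $H_\xi(x)$ in all types.

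Let $\CE_x(e)$ be the set of their joint eigenspaces in $M_e$. We can continue eigenspaces along a real path which crosses the face $J$, and then return to $\al$ by $w_J$ (see Section~\ref{se:paths}). We denote this operation by $s_J$. Here is our main result.

\begin{thm}\label{th:main}
For every nilpotent $e$ and every $x\in\al$, there is a canonical bijection
$$\CE_x(e)\cong Y_e/A(e),\qquad E\mapsto Y_E,$$
with the following properties.
\begin{enumerate}
\item As a representation of $A(e)$, the eigenspace $E$ is the permutation representation $\C^{Y_E}$. In particular the spectrum on $M_e^{A(e)}$ is simple.
\item The bijection takes the monodromy $s_J$ to the wall-crossing $\wc_J$, for every $J$.
\end{enumerate}
\end{thm}

So when $A(e)$ acts trivially on cohomology, eigenlines correspond to simple modules, as predicted in \cite{HKRW}. In general the spectrum of the divisors is not simple, and the theorem describes its degeneracy exactly. For example, if $e$ is subregular in type $G_2$, then $Y_e$ is the set of vertices of the affine $D_4$ diagram and $A(e)=S_3$. The eigenspaces have dimensions $1,1,3$.

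The bijection is defined by a limit. The monodromy of the Knizhnik-Zamolodchikov (KZ) connection identifies $M_e$ with the specialization of $K^{\C^\times}(\CB_e)$ at a real number $v$. We prove that $E$ converges to the span of $Y_E$ as $v\to0$.

\subsection{Cells in affine Weyl groups}
Lusztig \cite{L2} attached to $e$ a two-sided cell $\mathbf c_e\subset\tW$, and every two-sided cell arises in this way. Losev \cite{Lo} defined an action of the cactus group on a finite Weyl group, and Bonnaf\'e \cite{Bon} extended it to arbitrary Coxeter groups. We use the version which permutes the right cells.

\begin{thm}\label{th:cells}
For every $x\in\al$, the set $\CE_x(e)$ is in canonical bijection with the set of right cells in $\mathbf c_e$. The monodromy of eigenspaces corresponds to the Losev-Bonnaf\'e action.
\end{thm}

This is an affine counterpart of the conjecture of Bonnaf\'e-Rouquier \cite{BR}, which describes the cells of a finite Coxeter group through the spectrum of rational Gaudin operators.

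\subsection{Harmonic norms}
The adiabatic theorem shows that the monodromy of eigenspaces is compatible with the unitary part of $T_{w_J}$ as $v\to0$ (Proposition~\ref{pr:adiabatic}). This leaves us with two orthogonal decompositions of $\C^{Y_e}$, one coming from eigenspaces and one from the canonical basis. The difficulty is to show that they are compatible. When $e$ is distinguished, there is no Hamiltonian torus whose parameters could be sent to infinity in order to compute the eigenspaces.

We prove instead that the limiting eigenprojections are \emph{integer} matrices (Theorem~\ref{th:integral}). An orthogonal projection with integer entries is a coordinate projection.

As $v\to0$, the KZ connection on a curve produces a harmonic map $h$ to the building of $GL_n$ over $\Q((v))$. Its differential is the spectrum of the Gaudin Hamiltonians, and its germ at a real point records the limiting eigenspaces. On the other hand, we can put $v=p^m$ and take a pluriharmonic map to the $p$-adic building. We show that the Calogero-Moser Hamiltonians are constant on each component of its spectral cover. So only finitely many such covers can occur (Theorem~\ref{th:rigid}).

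\subsection{Completion of the proof}
This finiteness implies that, for suitable $m$, the $p$-adic map has the same energy as $h$. It follows that $h$ is still harmonic after the substitution $v=p^m$. If $p$ occurred in a denominator of a limiting projection, then this substitution would fold $h$ along the real axis, in contradiction with the maximum principle.

\subsection{Related work}
For the symmetric group, the conjecture of Bonnaf\'e-Rouquier was proved by Brochier-Gordon-White \cite{BGW}, using \cite{HKRW}. Kamnitzer-Rybnikov \cite{KR} extended \cite{HKRW} to trigonometric Gaudin algebras of Lie algebras. The passage from braids to cactus groups by unitarization is due to Drinfeld; see \cite{KT} for crystals, and \cite{DP} for cactus groups and the asymptotic Hecke algebra.

The interpretation of WKB limits as harmonic maps to buildings is due to Katzarkov-Noll-Pandit-Simpson \cite{KNPS}. Lemma~\ref{le:criterion} and the first half of Proposition~\ref{pr:WKB} follow their arguments. The use of $p$-adic harmonic maps to prove integrality goes back to Gromov-Schoen \cite{GS}, and the spectral covers of such maps were introduced by Katzarkov and Zuo. The new steps here are the rigidity theorem and the energy comparison, in Sections~\ref{se:padic} and~\ref{se:integral}.

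We treat wall-crossing at the level of $K$-theory, and we do not address the conjecture of \cite{HKRW} for symplectic resolutions other than Slodowy varieties.

\section{Gaudin Hamiltonians}

\subsection{The definition}
The group $\tW$ acts on $\fh^*$, with walls $\alpha^\vee(x)\in\Z$. Let $U\subset\fh^*$ be the complement of the complex walls. We put $T^{reg}=U/Q$ and $X=U/\tW$. These are smooth affine varieties, and $T^{reg}$ is open in the torus $T=\fh^*/Q$.

The graded affine Hecke algebra $\HH=\C W\otimes S(\fh^*)$ has relations $s_\alpha\xi-s_\alpha(\xi)s_\alpha=\alpha^\vee(\xi)$ for simple roots $\alpha$. Its centre is $S(\fh^*)^W$, see \cite{L1}. The elements $\tilde\xi=\xi-\frac12\sum_{\alpha>0}\alpha^\vee(\xi)s_\alpha$ satisfy $w\tilde\xi w^{-1}=\widetilde{w\xi}$. For $x\in U$, define
\begin{equation}\label{eq:H}
H_\xi(x)=-2\pi i\,\tilde\xi+\pi\sum_{\alpha>0}\alpha^\vee(\xi)\cot(\pi\alpha^\vee(x))\,s_\alpha .
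\end{equation}
These are the coefficients of Cherednik's affine KZ connection \cite[Chapter 1]{Ch}. They are $Q$-periodic in $x$ and satisfy
\begin{equation}\label{eq:flat}
[H_\xi,H_\eta]=0,\quad \partial_\xi H_\eta=\partial_\eta H_\xi,\quad wH_\xi(x)w^{-1}=H_{w\xi}(wx).
\end{equation}
We write $x\to i\infty$ when $\Im\alpha^\vee(x)\to+\infty$ for all $\alpha>0$. In this limit $H_\xi(x)\to-2\pi i\xi$.

A finite-dimensional $\HH$-module is \emph{unitary} if it has an inner product for which $W$ is unitary and $\tilde\xi$ is skew-Hermitian for real $\xi$. Then $H_\xi(x)$ is Hermitian for real $x$ and $\xi$.

\begin{prop}\label{pr:simple}
Let $M$ be an irreducible $\HH$-module which contains a one-dimensional representation of $W$. For any $x\in U$, every joint eigenspace of the $H_\xi(x)$ in $M$ is a line.
\end{prop}

\begin{proof}
Let $u\ne0$ be a joint eigenvector. By \eqref{eq:H}, $\tilde\xi u\in\C Wu$ for all $\xi$. So $\C Wu$ is an $\HH$-submodule, and it equals $M$. Hence a fixed $W$-equivariant projection onto the one-dimensional representation does not vanish on $u$. This projection is therefore injective on each joint eigenspace.
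\end{proof}

\subsection{Calogero-Moser Hamiltonians}
The centre of $\HH$ gives the integrals of the classical trigonometric Calogero-Moser system, as follows. We write points of $T^*U$ as $(x,\psi)$, where $\psi$ is a linear function on $\fh^*$.

\begin{lem}\label{le:CM}
For each homogeneous $f\in S(\fh^*)^W$, there is a polynomial $P_f(x,\psi)$ in $\psi$ and the functions $\cot(\pi\alpha^\vee(x))$ such that $f=P_f(x,H(x))$ in $\HH$. Its leading term in $\psi$, and also its limit as $x\to i\infty$, is $f(i\psi/2\pi)$.
\end{lem}

\begin{proof}
By the PBW theorem, we can write $f=\sum_w wf_w(H(x))$ in a unique way, and the coefficients of the polynomials $f_w$ are polynomial in the cotangents. We have $[H_\xi,w]\equiv w(H_{w^{-1}\xi}-H_\xi)$ modulo $\C W$. Suppose that some $f_w$ with $w\neq1$ is non-zero, and let $d$ be the largest degree of these polynomials. Then $[H_\xi,f]$ has a non-zero part of degree $d+1$ for generic $\xi$. This is impossible, as $f$ is central. So we take $P_f=f_1$. The last assertion follows from the leading term and the limit of $H_\xi$.
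\end{proof}

The functions $P_f$ have poles on the walls, but they stay bounded along certain branches.

\begin{lem}\label{le:wall}
Let $x_1$ lie on exactly one wall, with root $\alpha$, and let $x=x_1+z\alpha/2$. Suppose that $z\to0$ and that $\psi$ varies so that
$$\psi(\alpha/2)=\epsilon/z+O(z),\qquad \psi(\xi)=O(1)\ \text{ if }\alpha^\vee(\xi)=0,$$
where $\epsilon=\pm1$. Then $P_f(x,\psi)$ is bounded.
\end{lem}

\begin{proof}
Consider the $\HH$-module generated by a vector $u$ with relations $H_\xi(x)u=\psi(\xi)u$. It has basis $\{wu\}_{w\in W}$, and $f$ acts on it by $P_f(x,\psi)$. Put $s=s_\alpha$ and write $u=u_++zu_-$, where $su_\pm=\pm\epsilon u_\pm$. The vectors $wu_\pm$, for $w$ in a set of representatives of $W/\langle s\rangle$, form a basis in which $W$ acts by constant matrices. It suffices to show that $\tilde\xi u_\pm$ have bounded coordinates.

Write $H_\xi(x)=\alpha^\vee(\xi)s/z+R+zR'$, where $R+2\pi i\tilde\xi$ and $R'$ are even holomorphic functions of $z$ with values in $\C W$. If $\alpha^\vee(\xi)=0$, then by \eqref{eq:flat}, $s$ commutes with $R$ and anticommutes with $R'$. Separating the eigenspaces of $s$ in the defining relation, we get
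$$Ru_+=\psi(\xi)u_+-z^2R'u_-,\qquad Ru_-=\psi(\xi)u_--R'u_+.$$
If $\xi=\alpha/2$, then $s$ anticommutes with $R$ and commutes with $R'$, and we get
$$Ru_+=(z\psi(\xi)+\epsilon)u_--z^2R'u_-,\qquad Ru_-=\frac{\psi(\xi)-\epsilon/z}{z}\,u_+-R'u_+.$$
All these coefficients are bounded.
\end{proof}

\section{Monodromy and based modules}

\subsection{The KZ connection}\label{se:paths}
Fix a unitary $\HH$-module $M$ and a point $x_0\in\al$. The group $\tW$ acts on $M$ through $W$. For $\tau>0$, consider the system
\begin{equation}\label{eq:KZ}
\partial_\xi y=i\tau H_\xi(x)y,\qquad\text{and put } v=e^{-\pi\tau}.
\end{equation}
By \eqref{eq:flat}, it defines a local system on $X$. Parallel transport along real paths is unitary. The fundamental group of $X$ is the braid group of $\tW$. Its generator $T_i$ is represented by a path from $x_0$ to $s_ix_0$ which makes a clockwise half-turn about the wall. We write $M_\tau$ for $M$ with this monodromy action.

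Let $J\subsetneq\tI$ be non-empty. A \emph{$J$-path} is a real polygonal path from $x_0$ to $w_Jx_0$ which stays in $\al$, passes straight through one point of the open face $J$, and then stays in $w_J\al$. Near the crossing, write it as $x_J+\zeta\eta$. The operators $\zeta H_\xi$ are analytic in $\zeta$, commute, and are Hermitian for real $\zeta$. By Rellich's theorem, they have an analytic orthonormal eigenbasis.

Suppose that the number of joint eigenspaces is constant on $\al$. Then a joint eigenspace $E$ at $x_0$ continues along the whole $J$-path. Applying $w_J$ at the end, we get an eigenspace $s_J(E)$ at $x_0$. For $M=M_e$, the proof of Theorem~\ref{th:main} will show that it does not depend on the $J$-path. We write $\Pi_E$ for the orthogonal projection onto $E$.

\begin{prop}\label{pr:adiabatic}
\begin{enumerate}
\item The operators $T_i$ on $M_\tau$ are self-adjoint and satisfy $(T_i-v^{-1})(T_i+v)=0$.
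\item Suppose that the number of joint eigenspaces is constant on $\al$. Let $\sigma_J$ be the unitary factor in the polar decomposition of $T_{w_J}$. Then $\sigma_J\Pi_E\sigma_J^{-1}\to\Pi_{s_J(E)}$ as $\tau\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
On the line $x_J+\zeta\eta$, the residue of $H_\eta$ is the sum $Z$ of the reflections of the parabolic subgroup. Since $i\tau Z$ has imaginary eigenvalues, there is a fundamental solution $F(\zeta)\zeta^{i\tau Z}$ with $F$ holomorphic and $F(0)=1$. For real $\zeta$, the solution $F(\zeta)|\zeta|^{i\tau Z}$ is unitary. Using it as initial data at $x_J$, we get unitary transport operators $U_1$ from $x_0$ to $x_J$, and $U_2$ from $x_J$ to $w_Jx_0$. A clockwise half-turn of $\zeta$ represents the braid $T_{w_J}$. Hence
$$T_{w_J}=w_JU_2\,v^{-Z}U_1,\qquad \sigma_J=w_JU_2U_1 .$$
For $J=\{i\}$ and a symmetric path, this gives $T_i=U_1^{-1}s_iv^{-s_i}U_1$, which proves (1).

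For (2), we must show that the real transport preserves eigenspaces in the limit. Consider one segment of the path, with direction $\eta$ and parameter $\zeta$. Let $g(\zeta)$ be an analytic unitary matrix such that all $g^{-1}H_\xi g$ are diagonal, with entries $\psi_j(\xi)$. Put $\Gamma=g^{-1}g'$. Let $\phi_j$ be a primitive of $\psi_j(\eta)$, where we use $\log|\zeta|$ as the primitive of $1/\zeta$. After the substitution $y=g\operatorname{diag}(e^{i\tau\phi_j})c$, the equation becomes
$$c_j'=-\sum_k\Gamma_{jk}e^{i\tau(\phi_k-\phi_j)}c_k .$$
The transport $U_2U_1$ corresponds to solutions $c$ which are continuous at the crossing.

Suppose that $j$ and $k$ belong to different joint eigenspaces. Differentiating $[H_\xi,H_\eta]=0$ along $\xi$ gives $[H_\xi,\partial_\eta H_\xi]=[H_\eta,\partial_\xi H_\xi]$. Its $(j,k)$ entry shows that $\Gamma_{jk}(\psi_j(\xi)-\psi_k(\xi))^2$ is a multiple of $\psi_j(\eta)-\psi_k(\eta)$. So either $\Gamma_{jk}=0$, or $\phi_k-\phi_j$ has finitely many critical points. In both cases the integrals of $\Gamma_{jk}e^{i\tau(\phi_k-\phi_j)}$ over subintervals tend to zero uniformly.

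Only such pairs $(j,k)$ contribute to the derivative of the squared length of the component of $c$ in one eigenspace. Since $c$ is Lipschitz uniformly in $\tau$, integration by parts shows that this length changes by $o(1)$.
\end{proof}

\subsection{Based modules and wall-crossing}\label{se:wc}
We normalize $\CH$ by the relation in Proposition~\ref{pr:adiabatic}(1). A \emph{based module} is an $\CH$-module $N=\Z[v^{\pm1}]^Y$, with $Y$ finite, together with a symmetric bilinear form such that the $T_i$ are self-adjoint and
$$(y,y')\in\delta_{yy'}+v\Z[v]\qquad(y,y'\in Y).$$
For small $v>0$, the specialization $N_v=\C^Y$ is then a Hilbert space.

The element $T_{w_J}^2$ acts semisimply, with eigenvalues of the form $v^{2k}$, $k\in\Z$. Their differences are units of $\Z((v))$. So
$$\sigma_J=T_{w_J}(T_{w_J}^2)^{-1/2}$$
is a polynomial in $T_{w_J}$ with coefficients in $\Z((v))\cap\Q(v)$. It preserves the form, so its matrix has no pole at $v=0$. Its value $\bar\sigma_J$ at $v=0$ is an orthogonal integer matrix, that is, a signed permutation matrix. We define $\wc_J$ to be the underlying permutation of $Y$. The cactus relations hold because $T_{w_J}^2$ is central in the parabolic subalgebra.

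The next lemma shows that $\wc_J$ is the usual wall-crossing bijection. Its hypothesis is the statement in $K$-theory that $T_{w_J}$ is a perverse equivalence with bijection $\pi$; see \cite{Lo,BL1}.

\begin{lem}\label{le:perverse}
Suppose that $T_{w_J}$ preserves a filtration of $N$ by spans of subsets of $Y$, and acts on the associated graded by $y\mapsto\pm v^{k_y}\pi(y)$, for a permutation $\pi$. Then $\wc_J=\pi$.
\end{lem}

\begin{proof}
The eigenvalues of $T_{w_J}$ are real for small $v>0$, so $\pi$ has no cycles of length greater than two. Thus $T_{w_J}^2$ is diagonal on the associated graded, and $\sigma_J$ acts there by a monomial matrix with permutation $\pi$. Finally $\bar\sigma_J$ is orthogonal and block triangular, hence block diagonal.
\end{proof}

\begin{defn}\label{def:form}
Let $M$ be a unitary $\HH$-module on which the elements $2\xi$, $\xi\in Q$, have integer eigenvalues. A \emph{based form} of $M$ is a based module $N$ such that $N\otimes\Q(v)$ is a direct sum of absolutely irreducible modules, and $M_\tau\cong N_v$ for all large $\tau$.
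\end{defn}

By polar decomposition, we can choose isomorphisms $\iota_\tau:M_\tau\to N_v$ which are isometries. The next four sections are devoted to the proof of the following result.

\begin{thm}\label{th:integral}
Let $N$ be a based form of $M$, and let $E$ be a joint eigenspace of the $H_\xi(x_0)$. As $\tau\to\infty$, every limit point of the matrices $\iota_\tau\Pi_E\iota_\tau^{-1}$ is the orthogonal projection onto the span of a subset of $Y$.
\end{thm}

\section{Generalities on norms on local systems}

\subsection{The space of norms}
All non-archimedean fields below are spherically complete. Let $V$ be a vector space of dimension $n$ over such a field, and let $\CN(V)$ be the set of ultrametric norms on $V$. This is the extended building of $GL(V)$; see \cite{Pa} for the following facts.

A basis $e_1,\dots,e_n$ is \emph{orthogonal} for $h$ if $h(\sum c_je_j)=\max|c_j|h(e_j)$. Any two norms $h,h'$ have a common orthogonal basis. Let $d_1\ge\dots\ge d_n$ be the numbers $\log(h'(e_j)/h(e_j))$. Then $d_1+\dots+d_k$ is the maximum of $\log(h'/h)$ on $\Lambda^kV$. The distance $(\sum d_j^2)^{1/2}$ makes $\CN(V)$ a complete CAT(0) space. The norms with a given orthogonal basis form a convex Euclidean subspace. Extension of the field preserves the numbers $d_j$, and embeds $\CN(V)$ as a closed convex subset.

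Suppose that $V=V'\oplus V''$, and let $u',u''$ span the top exterior powers of the summands. By Cramer's rule, the sum is orthogonal for $h$ if and only if
\begin{equation}\label{eq:Hadamard}
h(u'\wedge u'')=h(u')h(u'').
\end{equation}

\begin{lem}\label{le:path}
Let $h_t$, $a\le t\le b$, be a path of norms. Suppose that locally in $t$ there is a common orthogonal basis for which the functions $\log h_t(e_j)$ are $C^1$. Let $\ell_1(t)\ge\dots\ge\ell_n(t)$ be their derivatives. Then for the pair $(h_a,h_b)$,
\begin{equation}\label{eq:partial}
d_1+\dots+d_k\le\int_a^b(\ell_1+\dots+\ell_k)\,dt .
\end{equation}
Equality holds if $k=n$, or if $\ell_k>\ell_{k+1}$ on $[a,b]$.
\end{lem}

\begin{proof}
Passing to $\Lambda^kV$, we may assume that $k=1$. For any vector $u$, the function $\log h_t(u)$ is locally a maximum of functions whose derivatives are among the $\ell_j$. This gives the inequality. If $\ell_1>\ell_2$, then once the function with derivative $\ell_1$ attains this maximum, it continues to do so. So we get equality by taking for $u$ the fastest basis vector at $t=a$.
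\end{proof}

\subsection{Multivalued forms}
A \emph{multivalued form} of degree $n$ on a smooth variety is an effective cycle $\Sigma$ in its cotangent bundle, of degree $n$ over the variety, whose components are finite and surjective over it. It is \emph{tame} if it extends to a finite cycle in the logarithmic cotangent bundle of a normal crossings compactification, and its residues are real. Tameness is preserved by pullback, since the new residues are integer combinations of the old ones. Near a puncture $z=0$ of a curve, the sheets of a tame form are convergent Puiseux series
$$\lambda_j=(r_j+O(|z|^c))\,dz/z,\qquad r_j\in\mathbb R,\ c>0.$$

A \emph{norm} on a local system $\CV$ is a locally Lipschitz family $h$ of norms on its stalks. We say that $h$ is \emph{diagonal along $\Sigma$} near a point if $\Sigma$ is there the sum of the graphs of holomorphic forms $\lambda_j$, and there is a flat basis $e_j$, orthogonal at all nearby points, such that
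$$d\log h(e_j)=-\tfrac1\pi\Im\lambda_j .$$
The values of the forms $-\frac1\pi\Im\lambda_j$ on a tangent vector are called the \emph{speeds} of $\Sigma$.

Now let $C$ be a curve. A point of $C$ is \emph{ordinary} if the sheets of $\Sigma$ are holomorphic near it, and any two of them are either identical or different at that point. All but finitely many points are ordinary. We call $h$ a \emph{$\Sigma$-norm} if it is diagonal along $\Sigma$ near every ordinary point. A smooth path of ordinary points is \emph{non-critical} if distinct sheets have distinct speeds along it.

\begin{lem}\label{le:criterion}
A norm $h$ on a curve is a $\Sigma$-norm if and only if the conclusion of Lemma~\ref{le:path} holds along all short non-critical paths, with $\ell_j$ the speeds of $\Sigma$.
\end{lem}

\begin{proof}
One direction is Lemma~\ref{le:path}. Conversely, assume its conclusion. Along a non-critical path, the speeds fall into blocks of equal functions. We have equality in \eqref{eq:partial} at the end of each block, and the $d_j$ are decreasing. Hence $d_j=\int\ell_j$ for all $j$.

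Choose a short non-critical segment $[a,b]$ whose midpoint is a given ordinary point. Take a basis $e_j$ orthogonal for $h_a$ and $h_b$, in the order of the $d_j$. For $z$ near the midpoint, the segments $[a,z]$ and $[z,b]$ are non-critical, with the same order of sheets. So the $d_j$ add along the broken path $a,z,b$.

The vector $u'=e_1\wedge\dots\wedge e_k$ has the largest possible growth from $a$ to $b$. It must therefore have the largest possible growth on both segments. Likewise $u''=e_{k+1}\wedge\dots\wedge e_n$ has the smallest possible growth on both. Thus \eqref{eq:Hadamard} holds for $h_z$ and for every $k$. So the basis is orthogonal for $h_z$, and $\log(h_z(e_j)/h_a(e_j))=-\frac1\pi\Im\int_a^z\lambda_j$.
\end{proof}

\subsection{Energy}
A norm on a local system over $C$ is an equivariant map from the universal cover to $\CN(V)$. So it has an energy in the sense of Korevaar-Schoen. It is \emph{harmonic} if it minimizes energy locally. We use the following standard facts about maps to complete CAT(0) spaces, see \cite{KS,EF}. The Dirichlet problem is solvable, and its solutions are locally Lipschitz. The distance between two harmonic maps is subharmonic, and so is any convex Lipschitz function of a harmonic map.

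Comparing with solutions of the Dirichlet problem, we get two consequences. A harmonic norm minimizes energy among all its compactly supported modifications. A bounded harmonic map on a punctured disc extends harmonically to the disc. In particular, a $\Sigma$-norm is harmonic: near an ordinary point it is a harmonic map to a convex Euclidean subspace, and the other points are removable. Its energy density $e_\Sigma$ depends only on $\Sigma$.

\begin{lem}\label{le:puncture}
Let $h$ be a $\Sigma$-norm near a puncture, where $\Sigma$ is tame with residues $r_j$. Let $g$ be the counterclockwise monodromy.
\begin{enumerate}
\item The eigenvalues of $g$ have absolute values $e^{-2r_j}$.
\item Suppose that $g$ is diagonalizable, and that distinct eigenvalues have distinct absolute values. Then the forms $\lambda_j-r_j\,dz/z$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Order the residues so that $r_1\le\dots\le r_n$. Along a small circle, the speeds with respect to $\arg z$ are close to $-r_j/\pi$. Apply Lemma~\ref{le:path} to all multiples of this circle. We see that the spectral radius of $\Lambda^kg$ is at most the exponential of the integral in \eqref{eq:partial} over one turn. If $k=n$ or $r_k<r_{k+1}$, then the spectral radius and the operator norm of $\Lambda^kg$ both equal this bound. Shrinking the circle gives (1), as in the first paragraph of the previous proof.

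For (2), suppose that $r_k<r_{k+1}$. Let $V=V'\oplus V''$ be the decomposition which separates the $k$ largest eigenvalues from the others. Let $\mu$ be the largest eigenvalue of $\Lambda^kg$. The powers of $\mu^{-1}\Lambda^kg$ have norm one. They converge to the projection onto the line through $u'$, whose norm is $h(u')h(u'')/h(u'\wedge u'')$. So by \eqref{eq:Hadamard}, the eigenspaces of $g$ are orthogonal at all points near the puncture.

Multiply $h$ on each eigenspace by $\exp(r\arg z/\pi)$, where $r$ is the corresponding residue. We get a single-valued harmonic map on the punctured disc, with the same radial speeds as $h$. These speeds are $O(|z|^{c-1})$, so the map is bounded. It therefore extends to a Lipschitz map near $0$. Thus the radial speeds are bounded, and the Puiseux series of $(\lambda_j-r_j\,dz/z)/dz$ has no negative powers.
\end{proof}

We say that a norm is \emph{dominated} by $\Sigma$ if the length of its restriction to any path is at most $\int(\sum\ell_j^2)^{1/2}$, where $\ell_j$ are the speeds of $\Sigma$.

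\begin{lem}\label{le:energy}
Let $\Sigma,\Sigma'$ be tame forms on an affine curve $C$, with the same multiset of residues at each puncture. Let $h$ be a $\Sigma$-norm, and let $h'$ be a norm on the same local system which is dominated by $\Sigma'$. Then
$$\int_C(e_{\Sigma'}-e_\Sigma)\ge0.$$
If equality holds, then $h'$ is harmonic.
\end{lem}

\begin{proof}
Write $z=e^{-t+i\theta}$ near each puncture. For both forms, the speeds along $t$ are $O(e^{-ct})$, and the speeds along $\theta$ are $-r_j/\pi+O(e^{-ct})$. So the integral converges, and the distance between $h$ and $h'$ is bounded.

Let $h''$ be a compactly supported modification of $h'$, and let $\delta$ be the resulting change of energy. For large $R$, take the norm which equals $h''$ for $t\le R$, equals $h$ for $t\ge2R$, and interpolates along geodesics, linearly in $t$, in between. By convexity of the distance, its energy on $R\le t\le2R$ exceeds that of $h$ by at most $O(1/R)$. It is a compactly supported modification of $h$. Letting $R\to\infty$, we get
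$$0\le\delta+\int_C(e_{\Sigma'}-e_\Sigma).$$
The choice $h''=h'$ gives the inequality. If the integral vanishes, then $\delta\ge0$ for all $h''$.
\end{proof}

\subsection{Ultraproducts}
Let $F_m$ be a sequence of fields of characteristic zero, with absolute values $|\cdot|_m$ and elements $v_m$. Suppose that $|v_m|_m=e^{-1}$, and that $|k|_m\to1$ for each non-zero integer $k$. Fix a non-principal ultrafilter. The bounded sequences, modulo those whose absolute values have ultralimit zero, form a spherically complete non-archimedean field $\Omega$. It contains
$$K=\Q((v)),\qquad |v|=e^{-1},\quad |\Q^\times|=1,$$
with $v=(v_m)$. A sequence of norms on $F_m^Y$, at bounded distance from the standard norms, has an ultralimit in $\CN(\Omega^Y)$.

\section{The limit of the KZ connection}

Let $M$ and $N$ be as in Theorem~\ref{th:integral}. Fix a sequence $\tau\to\infty$ along which all the matrices $\iota_\tau\Pi_E\iota_\tau^{-1}$ converge. Their limits $\pi_E$ form a complete system of orthogonal projections of $\C^Y$, for the standard inner product.

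\subsection{The curve}\label{se:curve}
For a strictly dominant $\omega\in Q$, let
$$C_\omega=\{\zeta\in\C/\Z: x_0+\zeta\omega\in U\}.$$
This curve maps to $T^{reg}$. Let $\Sigma$ be the multivalued form on $C_\omega$ given by the eigenvalues of $H_\omega\,d\zeta$ on $M$.

The form $H_\omega\,d\zeta$ has simple poles. Its residue at a real puncture is the sum of the reflections in a finite reflection subgroup. Its residues at the two ends are conjugate to $-\omega$ and $w_0(\omega)$. So $\Sigma$ is tame, with residues $r_j\in\frac12\Z$. The monodromy of \eqref{eq:KZ} around a puncture has eigenvalues $v^{2r_j}$. This holds for all large $\tau$. Hence the corresponding braid has characteristic polynomial
\begin{equation}\label{eq:char}
\prod_j(t-v^{2r_j})
\end{equation}
on $N$.

We now choose $\omega$ so that the eigenspaces of $H_\omega(x_0)$ are the joint eigenspaces, and put $C=C_\omega$. The operator $H_\omega$ is Hermitian for real $\zeta$. It follows that its eigenvalues $\mu_j(\zeta)$ are holomorphic near $0$ and real on the real axis, and that it is diagonalizable at all ordinary points.

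The point $\zeta=0$ is ordinary as long as $x_0$ has the largest possible number of joint eigenspaces. In fact every $x_0\in\al$ has this property in the situation of Theorem~\ref{th:main}. For a general module $M$, \emph{we assume it from now on, and include it among the hypotheses of Theorem~\ref{th:integral}}. We call such points $x_0$ generic.

\begin{prop}\label{pr:WKB}
The local system $N\otimes K$ on $C$ has a $\Sigma$-norm $h$ with the following property. Near $\zeta=0$, it has an orthogonal basis $e_j\in\Q^Y$ with
$$\log h_\zeta(e_j)=f_j(\zeta):=-\frac1\pi\Im\int_0^\zeta\mu_j\,d\zeta ,$$
and $e_j$ lies in the image of $\pi_E$, where $E$ is the eigenspace with eigenvalue $\mu_j(0)$.
\end{prop}

\begin{proof}
Let $\Omega$ be the ultraproduct of the fields $\C$, with absolute values $|\cdot|^{1/\pi\tau}$. For $u\in N_v$, let $y$ be the solution of \eqref{eq:KZ} on $C$ with $y(0)=\iota_\tau^{-1}u$. The functions $u\mapsto|y(\zeta)|^{1/\pi\tau}$ have an ultralimit $h_\zeta$. By Gronwall's inequality, $h$ is a norm on the local system $N\otimes\Omega$. At $\zeta=0$ it is the standard norm on $\Omega^Y$.

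Along a non-critical path, we pass to an eigenbasis of $H_\omega$. The equation becomes $\dot y=(\tau\Lambda+\Gamma)y$, where $\Gamma$ is independent of $\tau$, and $\Lambda$ is diagonal with real parts $\pi\ell_1\ge\dots\ge\pi\ell_n$. So $\log|y|$ has derivative at most $\pi\tau\ell_1+O(1)$. Suppose that $\ell_k>\ell_{k+1}$, and split $y=(y',y'')$ after the $k$th coordinate. For any $c>0$ and all large $\tau$, the cone $|y'|\ge c|y''|$ is preserved by the flow. Inside this cone,
\begin{equation}\label{eq:cone}
\frac{d}{dt}\log|y'|\ge\pi\tau\ell_k-O(1).
\end{equation}
These two estimates, applied to the exterior powers of the equation, give the conclusion of Lemma~\ref{le:path} for $h$. By Lemma~\ref{le:criterion}, $h$ is a $\Sigma$-norm.

Next we descend to $K$. The subset $\CN(K^Y)\subset\CN(\Omega^Y)$ is closed, convex and invariant under monodromy. So the distance from $h_\zeta$ to this subset is a subharmonic function on $C$. It is bounded, because the radial speeds are integrable at the punctures. Hence it is constant, and it vanishes at $\zeta=0$. Thus $h$ is defined over $K$. By Lemma~\ref{le:criterion}, it is a $\Sigma$-norm over $K$.

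Take a basis of $K^Y$ which diagonalizes $h$ near $0$, scaled to have norm one at $0$. Let $e_j\in\Q^Y$ be the constant terms of these vectors. As long as all $|f_j|<\frac12$, the omitted terms are strictly shorter than the vectors themselves. So the $e_j$ form an orthogonal basis with the same lengths.

Suppose that $\pi_{E'}e_j\ne0$ for an eigenspace $E'$ whose eigenvalue is different from $\mu_j(0)$. Along one of the two imaginary directions from $0$, the sheet of $E'$ is faster than the sheet $\mu_j$. The vectors $\iota_\tau^{-1}e_j$ have components in $E'$ of length bounded below. So \eqref{eq:cone} shows that $\log h(e_j)$ grows faster than $f_j$, a contradiction.
\end{proof}

\section{The $p$-adic norms}\label{se:padic}

\subsection{Existence}
We use the following theorem. It is due to Gromov-Schoen \cite{GS} for projective varieties, and to Brotbek-Daskalopoulos-Deng-Mese \cite{BDDM} in general; see also \cite{DM} for reductive groups.

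\begin{thm}\label{th:BDDM}
Let $\CV$ be a $\Q_p$-local system on a smooth complex quasi-projective variety, whose monodromy has connected reductive Zariski closure. After a finite extension of $\Q_p$, there are a norm on $\CV$ and a tame multivalued form such that the norm is diagonal along the form outside a closed set of Hausdorff codimension at least two.
\end{thm}

Let us translate from the language of these references. They construct a locally Lipschitz equivariant pluriharmonic map, of logarithmic energy growth, to the extended building of the Zariski closure. Outside a closed set of codimension two it locally lands in an apartment, and its $(1,0)$-differential is a multivalued logarithmic form. We compose it with an equivariant map to $\CN(V)$ which is affine on apartments \cite{La}. Logarithmic energy growth says that the energy of a long cylinder around a boundary divisor exceeds the minimum allowed by its monodromy by a bounded amount. So the speeds along the axis of the cylinder tend to zero, which in our normalization means that the residues are real.

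The pullback of this norm to any curve is a $\Sigma$-norm for the pulled-back form. Indeed, almost every small translate of a short path, in a coordinate chart, misses the exceptional set. We apply Lemma~\ref{le:path} to these translates, pass to the limit, and use Lemma~\ref{le:criterion}.

\subsection{Specializing the Hecke module}
Fix a prime $p$. For $m\ge1$, let $N_m$ be the $\Q_p$-local system on $X$ obtained from $N$ by putting $v=p^m$. We rescale the absolute value so that $|p^m|_m=e^{-1}$.

Fix a decomposition of $N\otimes\Q(v)$ into absolutely irreducible summands. For large $m$, it specializes to such a decomposition of $N_m$. The operator $vT_i$ is semisimple with eigenvalues among $1,-p^{2m}$, so it generates a group with connected Zariski closure. Thus on each summand, the operators $vT_i$ generate a group with connected reductive Zariski closure, and Theorem~\ref{th:BDDM} applies.

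The twist by the character $T_i\mapsto v$ is undone by multiplying the norm by $\exp(\pm\arg\Delta/2\pi)$, where $\Delta=\prod_{\alpha>0}\sin^2(\pi\alpha^\vee(x))$. This preserves tameness. Taking the orthogonal sum over the summands, we get a norm $h_m$ on $N_m$, over a finite extension $F_m$ of $\Q_p$, and a tame form $\Sigma_m$ on $X$.

By \eqref{eq:char} and Lemma~\ref{le:puncture}(1),
\begin{equation}\label{eq:res}
\Sigma_m\text{ and }\Sigma\text{ have the same residues at each puncture of each }C_\omega .
\end{equation}

\begin{thm}\label{th:rigid}
The functions $P_f$ are constant on every irreducible component of the pullback of $\Sigma_m$ to $T^{reg}$. As $m$ varies, there are only finitely many possibilities for $\Sigma_m$.
\end{thm}

\begin{proof}
The elementary symmetric functions of the values of $P_f$ on the fibres of $\Sigma_m$ are regular functions on $T^{reg}$. Choose a smooth projective toric compactification of $T$. We show that these functions have no poles on it.

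At a generic point of a toric divisor, the functions $\cot(\pi\alpha^\vee(x))$ are regular and the vector fields $\partial_\xi$ are logarithmic. By tameness, $\psi$ is bounded on $\Sigma_m$ near such a point. So $P_f$ is bounded there.

Now let $x_1$ be a generic point of a wall, and put $x=x_1+z\alpha/2$. If $\alpha^\vee(\xi)=0$, then $\psi(\xi)$ is bounded on $\Sigma_m$ by tameness. The image of this punctured disc in $X$ has coordinate $z^2$. Its monodromy is conjugate to some $T_i^{-1}$, which is diagonalizable with eigenvalues among $v,-v^{-1}$. By Lemma~\ref{le:puncture}, each sheet restricts to
$$\Bigl(\pm\frac1{2z^2}+O(1)\Bigr)d(z^2)=\Bigl(\pm\frac1z+O(z)\Bigr)dz .$$
So $P_f$ is bounded, by Lemma~\ref{le:wall}.

Hence the symmetric functions are constant, and $P_f$ takes finitely many values on $\Sigma_m$. So for each component there is $a\in\fh$ such that $P_f=f(a)$ on it for all $f$.

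Consider the end $\Im\zeta\to+\infty$ of a curve $C_\omega$. By Lemma~\ref{le:CM}, along a sheet of our component $i\psi/2\pi$ tends to $wa$ for some $w\in W$. This sheet has residue $-\omega(wa)$. By \eqref{eq:res}, $\omega(wa)$ is an eigenvalue of $\omega$ on $M$. Let $r$ be the rank of $\fg$, and fix $r|W|$ strictly dominant elements $\omega\in Q$, any $r$ of which are linearly independent. The same $w$ occurs for at least $r$ of them. So $a$ lies in a finite set which is independent of $m$.

Finally, the equations $P_f=f(a)$ define a variety which is finite over $T^{reg}$, because their leading terms have no common zero other than $\psi=0$. Thus $\Sigma_m$ is an effective cycle of degree $\dim M$ supported on a fixed finite set of irreducible varieties.
\end{proof}

\section{Integrality}\label{se:integral}

By Theorem~\ref{th:rigid}, we can restrict to an infinite set of integers $m$ for which $\Sigma_m$ is a fixed form $\Sigma'$. We compare the energies of $\Sigma$ and $\Sigma'$ on $C$ in two ways.

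\begin{lem}\label{le:lower}
We have $\int_C(e_{\Sigma'}-e_\Sigma)\ge0$.
\end{lem}

\begin{proof}
The norms $h_m$ are all dominated by $\Sigma'$. So any fixed braid has operator norm bounded independently of $m$, with respect to $h_m(x_0)$. On an absolutely irreducible summand of $N\otimes\Q(v)$, each matrix unit is a $\Q(v)$-linear combination of braids. Hence the matrix units also have bounded norms. After rescaling $h_m$ on each summand by a constant, the norms $h_m(x_0)$ are therefore at bounded distance from the standard norms.

Let $\Omega$ be the ultraproduct of the fields $F_m$. The ultralimit of the $h_m$ is a norm on $N\otimes\Omega$ which is dominated by $\Sigma'$. The norm $h$ of Proposition~\ref{pr:WKB}, extended to $\Omega$, is a $\Sigma$-norm on the same local system. So the result follows from \eqref{eq:res} and Lemma~\ref{le:energy}.
\end{proof}

\subsection{Specialization of norms}
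Let $R=\Z[v^{\pm1}]$, so that $N=R^Y$. We can substitute $v=p^m$ in a norm as follows.

\begin{lem}\label{le:sp}
There is a unique map $\sp:\CN(K^Y)\to\CN(F_m^Y)$ with the following property. If an $R$-basis of $R^Y$ is orthogonal for a norm, then its specialization is orthogonal for the image of this norm, with the same lengths. The map $\sp$ is $GL(R^Y)$-equivariant and does not increase distances.
\end{lem}

\begin{proof}
The chambers of $\CN(K^Y)$ which contain a given panel of the standard chamber form a copy of $\mathbb P^1(\Q)$. They are permuted transitively by a copy of $SL_2(\Z)$ in $GL(R^Y)$. Any two chambers are joined by a gallery, so $GL(R^Y)$ is transitive on chambers. Thus every norm has an orthogonal basis which is an $R$-basis of $R^Y$.

Suppose that $b_j$ and $b'_k=\sum g_{jk}b_j$ are two such bases for a norm $\nu$. Then $|g_{jk}|\nu(b_j)\le\nu(b'_k)$, and similarly for the inverse matrix. We have $|g(p^m)|_m\le|g|$ for all $g\in R$, so these inequalities survive specialization. Hence the two bases define the same norm $\sp(\nu)$.

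Equivariance is clear. The map is an isometry on each closed chamber, and a geodesic segment is covered by finitely many of them. So it does not increase distances.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integral}]
Let $h$ be the norm of Proposition~\ref{pr:WKB}. By Lemma~\ref{le:sp}, $h'=\sp\circ h$ is a norm on $N_m$ over $C$ which is dominated by $\Sigma$. Compare it with the $\Sigma'$-norm $h_m$. Lemma~\ref{le:energy} gives $\int_C(e_\Sigma-e_{\Sigma'})\ge0$, and Lemma~\ref{le:lower} shows that equality holds. Hence $h'$ is harmonic.

Let $c$ be a real number lying strictly between two consecutive eigenvalues of $H_\omega(x_0)$. Let $S_+\subset\Q^Y$ be spanned by the $e_j$ with $\mu_j(0)>c$, and let $S_-$ be spanned by the others. Put $L_\pm=S_\pm\cap\Z^Y$ and $k=\dim S_+$. Let $u$ generate $\Lambda^kL_+$, and let $q$ be the index of $L_+\oplus L_-$ in $\Z^Y$. On a small disc around $0$, the function
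$$\varphi(\zeta)=\log h'_\zeta(u)-\sum_{\mu_j(0)>c}f_j(\zeta)$$
is subharmonic. Indeed, the logarithm of the length of $u$ is a convex Lipschitz function of the norm, and the $f_j$ are harmonic.

Suppose that $\Im\zeta>0$. Then $f_j<f_l$ whenever $\mu_j(0)>\mu_l(0)$. Filter $\Q^Y$ by increasing $h_\zeta$-length, and choose a $\Z$-basis of $\Z^Y$ adapted to this filtration. Since $|\Q^\times|=1$ in $K$, this basis is orthogonal for $h_\zeta$, with the same lengths as the $e_j$. Its $k$ shortest vectors span $L_+$. So $\varphi(\zeta)=0$.

If $\Im\zeta<0$, the order of the lengths is reversed. Choose an adapted $\Z$-basis again. It begins with a basis of $L_-$, and ends with $k$ vectors which are strictly longer than the others. The coordinates of $u$ in the induced basis of $\Lambda^k\Z^Y$ are integers. Its coordinate along the product of the $k$ longest vectors is $\pm q$. So if $p$ divides $q$, then $\varphi(\zeta)<0$.

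In that case $\varphi$ is not constant, but attains its maximum at interior points of the disc. This is impossible, so $p$ does not divide $q$. As $p$ was arbitrary, we get $\Z^Y=L_+\oplus L_-$.

By Proposition~\ref{pr:WKB}, the subspaces $S_+$ and $S_-$ are orthogonal for the standard inner product. A vector of length one is not a sum of two non-zero orthogonal integer vectors. So each element of $Y$ lies in $S_+$ or in $S_-$. This holds for every $c$, and hence each $\pi_E$ is a coordinate projection.
\end{proof}

\section{Springer fibres}

\subsection{The modules}
We recall the known facts about $M_e$ and $N_e=K^{\C^\times}(\CB_e)$ which we need. Here $\C^\times$ acts through an $\mathfrak{sl}_2$-triple containing $e$. We normalize both modules to be tempered. The other normalization differs by the Iwahori-Matsumoto involution, which only changes the signs of $H_\xi$ and $\sigma_J$.

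\begin{enumerate}
\item We have $M_e=\bigoplus_\rho\rho\otimes M_{e,\rho}$, where $\rho$ runs over irreducible representations of $A(e)$. The non-zero $M_{e,\rho}$ are irreducible and tempered \cite{L4}, hence unitary \cite{BaM}. The elements $2\xi$, $\xi\in Q$, have integer eigenvalues. The module $M_e^{A(e)}$ contains the one-dimensional representation $H^0(\CB_e)$ of $W$.
\item For $0<v<1$, the non-zero $A(e)$-multiplicity spaces in the specialization of $N_e$ are irreducible \cite{KL}. By localization to $\CB_e^{\C^\times}$, their weights for the Bernstein subalgebra are obtained from the weights of $M_{e,\rho}$ by $\xi\mapsto v^{-2\xi}$.
\item With Lusztig's pairing and the canonical basis $Y_e$, the module $N_e$ is based \cite{L3,BM}. (Our $v$ is Lusztig's $v^{-1}$.) The group $A(e)$ preserves the pairing and permutes $Y_e$.
\end{enumerate}

\begin{lem}\label{le:Springer}
The module $N_e$ is a based form of $M_e$. The isometries $\iota_\tau$ can be chosen $A(e)$-equivariant.
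\end{lem}

\begin{proof}
The group $A(e)$ is a product of symmetric groups, so its representations are defined over $\Q$. By (2), $N_e\otimes\Q(v)$ is then a sum of absolutely irreducible modules.

The Bernstein subalgebra acts on $(M_{e,\rho})_\tau$ by the monodromy of \eqref{eq:KZ} near $x=i\infty$. There $i\tau H_\xi\to2\pi\tau\xi$, so its weights are again given by $v^{-2\xi}$. A module with positive real weights is determined by these weights up to semisimplification, by \cite{L1} and \cite[Theorem 5.5]{EM}. So $(M_{e,\rho})_\tau$ is isomorphic to the corresponding irreducible module in (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
First let $x_0\in\al$ be generic. An equivariant isometry $\iota_\tau$ is unique up to a scalar on each $A(e)$-isotypic component. So the matrix $\iota_\tau\Pi_E\iota_\tau^{-1}$ does not depend on this choice, and it is continuous in $\tau$. Its set of limit points is connected. By Theorem~\ref{th:integral}, this set is finite. So the matrix converges to the projection onto the span of a subset $Y_E\subset Y_e$.

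These subsets partition $Y_e$ and are stable under $A(e)$. Comparing characters, we get $E\cong\C^{Y_E}$. The number of orbits in $Y_E$ is $\dim E^{A(e)}$, which is at most one by Proposition~\ref{pr:simple}. So $Y_E$ is a single orbit.

In particular, at a generic point every joint eigenvalue on $M_e$ occurs on $M_e^{A(e)}$. By continuity, this holds at all points of $\al$. By Proposition~\ref{pr:simple}, the number of joint eigenspaces is therefore $\dim M_e^{A(e)}$ everywhere on $\al$. So all points of $\al$ are generic, and (1) is proved.

For (2), transport Proposition~\ref{pr:adiabatic}(2) to $N_v$ and let $\tau\to\infty$. We get $\bar\sigma_J\pi_E\bar\sigma_J^{-1}=\pi_{s_J(E)}$. Hence $Y_{s_J(E)}=\wc_J(Y_E)$, for every choice of $J$-path.
\end{proof}

\subsection{Cells}
Let $a=\dim\CB_e$. By \cite{L2}, $N_e\otimes\C(v)$ comes from a module over the asymptotic ring of $\mathbf c_e$. In particular, the trace of $v^{2a}T_wT_{w^{-1}}$ on $N_e$ has no pole at $v=0$. Since $N_e$ is based, the matrix of $v^aT_w$ has entries in $\Z[v]$. Its constant term $t_w$ vanishes for $w\notin\mathbf c_e$. For $w\in\mathbf c_e$, these constant terms represent the standard basis of the asymptotic ring, up to sign.

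Each right cell $\Gamma\subset\mathbf c_e$ contains one distinguished involution $d$. The corresponding idempotent is a symmetric integer matrix, so it is the projection onto the span of a subset $Y_\Gamma\subset Y_e$. For $w\in\Gamma$, the image of $t_w$ lies in this span. By the description of the asymptotic ring due to Bezrukavnikov-Ostrik \cite{BO} and Bezrukavnikov-Losev \cite{BL2}, the sets $Y_\Gamma$ are exactly the orbits of $A(e)$.

\begin{proof}[Proof of Theorem~\ref{th:cells}]
We match $E$ with $\Gamma$ when $Y_E=Y_\Gamma$. By Theorem~\ref{th:main}, it remains to compare $\wc_J$ with the Losev-Bonnaf\'e involution $\lambda_J$.

Recall its definition from \cite{Bon}. On the finite parabolic subgroup $W_J$, it is the permutation by which $T_{w_J}$ acts on the Kazhdan-Lusztig basis, up to monomial factors and modulo lower two-sided cells. It is extended to $\tW$ by $\lambda_J(uw')=\lambda_J(u)w'$, where $u\in W_J$ and $w'$ is minimal in $W_Jw'$.

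Apply Lemma~\ref{le:perverse} to the regular representation of the Hecke algebra of $W_J$, with its Kazhdan-Lusztig basis. This basis is congruent to $\{T_u\}$ modulo $v$. So $\sigma_JT_u\equiv\pm T_{\lambda_J(u)}$ modulo $v$. Multiplying by $T_{w'}$, we get the same congruence for all elements of $\tW$. Now multiply by $v^a$, act on $N_e$, and put $v=0$. This gives
$$\bar\sigma_Jt_d=\pm t_{\lambda_J(d)}.$$
The image of the left side is the span of $\wc_J(Y_\Gamma)$. The image of the right side lies in the span of $Y_{\Gamma'}$, where $\Gamma'$ is the right cell of $\lambda_J(d)$. Both sets are single orbits, so they are equal.
\end{proof}

\begin{thebibliography}{BDDM}

\bibitem[BaM]{BaM} D. Barbasch and A. Moy, Reduction to real infinitesimal character in affine Hecke algebras, \emph{J. Amer. Math. Soc.} 6 (1993).

\bibitem[BL1]{BL1} R. Bezrukavnikov and I. Losev, On dimension growth of modular irreducible representations of semisimple Lie algebras, in \emph{Lie groups, geometry, and representation theory}, Progr. Math. 326 (2018).

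\bibitem[BL2]{BL2} R. Bezrukavnikov and I. Losev, Dimensions of modular irreducible representations of semisimple Lie algebras, \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution, \emph{Ann. of Math.} 178 (2013).

\bibitem[BO]{BO} R. Bezrukavnikov and V. Ostrik, On tensor categories attached to cells in affine Weyl groups II, \emph{Adv. Stud. Pure Math.} 40 (2004).

\bibitem[Bon]{Bon} C. Bonnaf\'e, Cells and cacti, \emph{Int. Math. Res. Not.} (2016).

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Cherednik algebras and Calogero-Moser cells, arXiv:1708.09764.

\bibitem[BMO]{BMO} A. Braverman, D. Maulik and A. Okounkov, Quantum cohomology of the Springer resolution, \emph{Adv. Math.} 227 (2011).

\bibitem[BGW]{BGW} A. Brochier, I. Gordon and N. White, Gaudin algebras, RSK and Calogero-Moser cells in type A, \emph{Proc. London Math. Soc.} 126 (2023).

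\bibitem[BDDM]{BDDM} D. Brotbek, G. Daskalopoulos, Y. Deng and C. Mese, Pluriharmonic maps into buildings and symmetric differentials, arXiv:2206.11835.

\bibitem[Ch]{Ch} I. Cherednik, \emph{Double affine Hecke algebras}, Cambridge University Press, 2005.

\bibitem[DJS]{DJS} M. Davis, T. Januszkiewicz and R. Scott, Fundamental groups of blow-ups, \emph{Adv. Math.} 177 (2003).

\bibitem[DM]{DM} Y. Deng and C. Mese, Existence and unicity of pluriharmonic maps to Euclidean buildings and applications, preprint, 2024.

\bibitem[DP]{DP} F. Dos Santos and J. Parkinson, Cells, cacti, and the asymptotic algebra, arXiv:2611.07439.

\bibitem[EF]{EF} J. Eells and B. Fuglede, \emph{Harmonic maps between Riemannian polyhedra}, Cambridge University Press, 2001.

\bibitem[EM]{EM} S. Evens and I. Mirkovi\'c, Fourier transform and the Iwahori-Matsumoto involution, \emph{Duke Math. J.} 86 (1997).

\bibitem[GS]{GS} M. Gromov and R. Schoen, Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one, \emph{Publ. Math. IH\'ES} 76 (1992).

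\bibitem[HKRW]{HKRW} I. Halacheva, J. Kamnitzer, L. Rybnikov and A. Weekes, Crystals and monodromy of Bethe vectors, \emph{Duke Math. J.} 169 (2020).

\bibitem[KR]{KR} J. Kamnitzer and L. Rybnikov, Cactus flower spaces and monodromy of Bethe vectors, preprint, 2025.

\bibitem[KT]{KT} J. Kamnitzer and P. Tingley, The crystal commutor and Drinfeld's unitarized $R$-matrix, \emph{J. Algebraic Combin.} 29 (2009).

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, Harmonic maps to buildings and singular perturbation theory, \emph{Comm. Math. Phys.} 336 (2015).

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Proof of the Deligne-Langlands conjecture for Hecke algebras, \emph{Invent. Math.} 87 (1987).

\bibitem[KS]{KS} N. Korevaar and R. Schoen, Sobolev spaces and harmonic maps for metric space targets, \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem[La]{La} E. Landvogt, Some functorial properties of the Bruhat-Tits building, \emph{J. Reine Angew. Math.} 518 (2000).

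\bibitem[Lo]{Lo} I. Losev, Cacti and cells, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem[L1]{L1} G. Lusztig, Affine Hecke algebras and their graded version, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem[L2]{L2} G. Lusztig, Cells in affine Weyl groups IV, \emph{J. Fac. Sci. Univ. Tokyo} 36 (1989).

\bibitem[L3]{L3} G. Lusztig, Bases in equivariant $K$-theory II, \emph{Represent. Theory} 3 (1999).

\bibitem[L4]{L4} G. Lusztig, Cuspidal local systems and graded Hecke algebras III, \emph{Represent. Theory} 6 (2002).

\bibitem[Pa]{Pa} A. Parreau, Immeubles affines: construction par les normes et \'etude des isom\'etries, \emph{Contemp. Math.} 262 (2000).

\end{thebibliography}

\end{document}
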